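\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vm}{\mathbf m}
\newcommand{\vS}{\mathbf S}
\newcommand{\vD}{\mathbf D}
\newcommand{\vT}{\mathbf T}
\newcommand{\vI}{\mathbf I}
\newcommand{\vA}{\mathbf A}
\newcommand{\vSig}{\boldsymbol\Sigma}
\newcommand{\vphi}{\boldsymbol\phi}
\newcommand{\vpsi}{\boldsymbol\psi}
\newcommand{\CB}{\mathcal B}
\newcommand{\CG}{\mathcal G}
\newcommand{\CN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
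\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Global Weak Solutions for a Heat-Conducting Two-Fluid System\\ of Ideal Gases in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a compressible system for two ideal gases with one velocity, one temperature and equal pressures. When one gas is absent, it is the Navier--Stokes--Fourier system with the Boyle--Mariotte law. We show that in a bounded planar domain it has global weak solutions for all data of finite energy and entropy and for all adiabatic exponents. No cold pressure is added. With an arbitrarily small radiation term, the viscosities and the heat conductivity may be constant. Without radiation we treat constant viscosities and a conductivity of at least quadratic growth; the entropy inequality then takes a weaker form on the vacuum. The proof uses convex test functions to estimate the density, and Lipschitz test functions carried by the flow to prove its compactness.
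\end{abstract}

\section{Introduction}

This paper concerns large solutions of a two-fluid model in which both fluids are ideal gases and heat conduction is taken into account. As in the barotropic model of Piasecki and Zatorska \cite{PZ}, the phases move with one velocity and are at the same pressure (the \emph{algebraic closure}). Here they also share one temperature $\theta$. With $\vr=\alpha^+\vr^++\alpha^-\vr^-$, the equations are
\begin{subequations}\label{sys}
\begin{align}
&\pt(\alpha^\pm\vr^\pm)+\Div(\alpha^\pm\vr^\pm\vu)=0,\\
&\pt(\vr\vu)+\Div(\vr\vu\otimes\vu)-\Div\vS+\nabla p=\mathbf 0,\\
&\pt e+\Div(e\vu)-\Div(\kappa(\theta)\nabla\theta)=\vS:\vD(\vu)-p\Div\vu,\label{sys:e}\\
&\alpha^++\alpha^-=1,\qquad p^+=p^-.
\end{align}
\end{subequations}
The gases have specific heats $c^\pm>0$ and adiabatic exponents $\gamma^\pm>1$. The pressures and the internal energy per unit volume are
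\begin{equation}\label{eos}
p^\pm=(\gamma^\pm-1)c^\pm\vr^\pm\theta,\qquad p=p^\pm+\tfrac a3\theta^4,\qquad
e=(c^+\alpha^+\vr^++c^-\alpha^-\vr^-)\theta+a\theta^4,
\end{equation}
where $a\ge0$ is the radiation constant. The viscous stress is
\[
\vS=2\mu(\theta)\vD(\vu)+\nu(\theta)\Div\vu\,\vI,\qquad \vD(\vu)=\tfrac12(\nabla\vu+\nabla\vu^T).
\]
The system is posed in a bounded domain $\Omega\subset\R^2$ of class $C^3$, with $\vu=\mathbf 0$ and $\partial_{\mathbf n}\theta=0$ on $\partial\Omega$.

It is convenient to work with the partial densities $R=\alpha^+\vr^+$ and $Q=\alpha^-\vr^-$. We put
\[
\vr=R+Q,\qquad Z=(\gamma^+-1)c^+R+(\gamma^--1)c^-Q,\qquad W=c^+R+c^-Q.
\]
These three functions are comparable, and each of them solves the continuity equation. Multiplying $p^\pm$ by $\alpha^\pm$ and adding, we get $p^\pm=Z\theta$. Hence $R,Q$ determine $\alpha^\pm,\vr^\pm$ away from the vacuum, and the pressure, the energy and the entropy per unit volume are
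\begin{equation}\label{pes}
p=Z\theta+\tfrac a3\theta^4,\qquad e=W\theta+a\theta^4,\qquad s=W\log\theta-Z\log Z+\tfrac43a\theta^3 .
\end{equation}
For smooth solutions, \eqref{sys:e} is equivalent to
\begin{equation}\label{ent}
\pt s+\Div(s\vu)-\Div(\kappa(\theta)\nabla\log\theta)=\sigma:=\frac{\vS:\vD(\vu)}{\theta}+\kappa(\theta)|\nabla\log\theta|^2 .
\end{equation}
We prescribe $R_0,Q_0,\theta_0$ and the momentum $\vm_0$ at $t=0$, and assume only that
\begin{equation}\label{data}
\begin{gathered}
R_0,Q_0\ge0,\qquad \theta_0>0,\qquad \int_\Omega\vr_0>0,\qquad \vm_0=\mathbf 0\ \text{ on }\{\vr_0=0\},\\
\frac{|\vm_0|^2}{\vr_0}+e_0+Z_0|\log Z_0|+W_0|\log\theta_0|\in L_1(\Omega).
\end{gathered}
\end{equation}

\subsection{Notation}
We write $L_r$ and $W^k_r$ for Lebesgue and Sobolev spaces, $\mathring W^1_r$ for functions with zero trace, and $\|\cdot\|_r$ for the norm of $L_r(\Omega)$. We set $\Omega_T=(0,T)\times\Omega$. The symbol $\nabla$ acts on $x$ only, and $\mathcal M$ is the Hardy--Littlewood maximal operator in $x$. For a function $b$ of one variable we put
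\[
b^\sharp(z)=zb'(z)-b(z).
\]
The class of all $b\in C^1([0,\infty))$ with $b(0)=0$ and compactly supported $b'$ is denoted by $\CB$. A sequence $f_n$ bounded in $L_\infty(0,T;L_1(\Omega))$ is called \emph{compact in time} if $t\mapsto\int_\Omega f_n\varphi$ is precompact in $L_1(0,T)$ for each $\varphi\in C_c^\infty(\Omega)$.

\subsection{Main results}
We use the notion of solution of Feireisl and Novotn\'y \cite{FN}.

\begin{df}\label{def}
A weak solution of \eqref{sys} is a quadruple $(R,Q,\vu,\theta)$ with $R,Q\ge0$, $\theta>0$ and, for every $T$,
\[
\vr|\vu|^2,\ e,\ s\in L_\infty(0,\infty;L_1(\Omega)),\qquad \vu\in L_{4/3}(0,T;\mathring W^1_{8/5}(\Omega)),\qquad\log\theta\in L_2(0,T;W^1_2(\Omega)),
\]
such that all integrands below are integrable and the following holds.

\noindent{\rm(i)} For $\varphi\in C^1_c([0,\infty)\times\overline\Omega)$, $f\in\{R,Q\}$ and $b\in\CB$,
\begin{gather}
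\iint f(\pt\varphi+\vu\cdot\nabla\varphi)=-\int_\Omega f_0\varphi(0),\notag\\
\iint b(Z)(\pt\varphi+\vu\cdot\nabla\varphi)-b^\sharp(Z)\Div\vu\,\varphi=-\int_\Omega b(Z_0)\varphi(0).\label{renorm}
\end{gather}
{\rm(ii)} For $\vphi\in C^1_c([0,\infty)\times\Omega)$,
\[
\iint\vr\vu\cdot(\pt\vphi+\vu\cdot\nabla\vphi)+p\Div\vphi-\vS:\nabla\vphi=-\int_\Omega\vm_0\cdot\vphi(0).
\]
{\rm(iii)} For $0\le\varphi\in C^1_c([0,\infty)\times\overline\Omega)$,
\begin{equation}\label{entw}
\iint s(\pt\varphi+\vu\cdot\nabla\varphi)-\kappa(\theta)\nabla\log\theta\cdot\nabla\varphi+\sigma\varphi\le-\int_\Omega s_0\varphi(0).
\end{equation}
{\rm(iv)} For almost every $t>0$, $\ \int_\Omega\big(\tfrac12\vr|\vu|^2+e\big)(t)=\int_\Omega\big(\frac{|\vm_0|^2}{2\vr_0}+e_0\big)$.
\end{df}

For a smooth weak solution, (iv) forces equality in (iii), so that \eqref{sys} holds. Throughout, $\mu,\nu\in C^1([0,\infty))$ and $\kappa\in C^2([0,\infty))$.

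\begin{thm}\label{t:1}
Let $\gamma^\pm>1$, $c^\pm>0$ and $a>0$. Assume that for some $K\ge1$
\begin{equation}\label{hyp1}
K^{-1}\le\mu(\theta)\le K(1+\theta),\qquad -\tfrac23\mu\le\nu\le K\mu,\qquad K^{-1}\le\kappa(\theta)\le K(1+\theta^3).
\end{equation}
Then for all data satisfying \eqref{data} the system \eqref{sys} has a global weak solution. Moreover, $Z\in C([0,\infty);L_1(\Omega))$ and $Z^{49/48}\theta\in L_1(\Omega_T)$ for every $T$.
\end{thm}

Constant coefficients satisfy \eqref{hyp1}. The second result concerns the ideal gas laws with no correction at all. Let $G(\theta)=\int_1^\theta\kappa(\tau)\tau^{-1}d\tau$, so that $\kappa(\theta)\nabla\log\theta=\nabla G(\theta)$.

\begin{thm}\label{t:2}
Let $\gamma^\pm>1$, $c^\pm>0$ and $a=0$. Assume that $\mu>0$ and $\nu\ge-\frac23\mu$ are constant, and that
\[
K^{-1}(1+\theta^\beta)\le\kappa(\theta)\le K(1+\theta^\beta)\qquad\text{for some }\beta\ge2.
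\]
Then the conclusion of Theorem \ref{t:1} holds with the following change in \eqref{entw}. The production $\sigma$ is replaced by $\sigma\one_{\{Z>0\}}$, and $\kappa(\theta)\nabla\log\theta\,dt$ is replaced by $\nabla\CG$. Here $\CG$ is a $W^1_{3/2}(\Omega)$-valued Radon measure on $[0,\infty)$ which agrees with $G(\theta)\,dt$ off the vacuum:
\begin{equation}\label{Gid}
b(Z)\,\CG=b(Z)G(\theta)\,dt\qquad\text{for all $b\in\CB$ vanishing near }0 .
\end{equation}
In particular, if $Z(t,\cdot)>0$ a.e.\ for every $t$, this is a weak solution in the sense of Definition \ref{def}.
\end{thm}

\subsection{Discussion}
For the barotropic two-fluid system, regular solutions were constructed in \cite{PZ}, locally in time or for small data. Large weak solutions were obtained by Bresch, Mucha and Zatorska \cite{BMZ} in the Stokes regime, and for the full momentum equation by Vasseur, Wen and Yu \cite{VWY}, Novotn\'y and Pokorn\'y \cite{NP} and Wen \cite{Wen}. A relaxation model has recently been derived from segregated flows by Burtea and Zatorska \cite{BZ}. Heat-conducting mixtures were treated in \cite{KNC}, under growth conditions on the pressure that exclude ideal gases.

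The obstacle for ideal gases is already present when $Q_0=0$. Then \eqref{sys} is the Navier--Stokes--Fourier system with the Boyle--Mariotte law. It is globally solvable in one dimension \cite{KS} and for small data \cite{Hoff}. In several dimensions, the large data theories of Feireisl \cite{F04}, Feireisl and Novotn\'y \cite{FN}, and Bresch and Desjardins \cite{BD} all use a \emph{cold pressure}, that is, a part of the pressure which does not vanish at zero temperature. The closest result known to us is that of Pokorn\'y and Sk\v r\'\i\v sovsk\'y \cite{PS}. They treat planar flows with a pressure of the form $\vr\theta+\vr\log^m(1+\vr)+\theta^4$, where $m>(17+\sqrt{417})/16$. To our knowledge, Theorems \ref{t:1} and \ref{t:2} are the first existence results for ideal gases with general large data in more than one dimension, even for a single gas.

Without cold pressure, the energy and the entropy bound the density only in $L\log L$. This is also the case for planar isothermal flows, which were treated by Plotnikov and Weigant \cite{PW} and Yu \cite{Yu}. In our problem there are two further difficulties. The velocity gradient is not known to be square integrable, and the pressure degenerates where the gas is cold. We overcome them in two steps.

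In Section \ref{s:dens} we show that the pressure carried by $\{\vr>k\}$ decays like a power of $k$. We test the equations with the gradient of a convex function of $(t,x)$, as in Serre's compensated integrability \cite{Serre}. The idea of capping the spatial Hessian to pay for the viscous stress is due to Hong, Peng and Zhu \cite{HPZ}, who used barycentric optimal transport to reach $\gamma>4/3$ for barotropic flows in three dimensions. Liu and Zhang \cite{LZ} then reached $\gamma>9/8$. Lemma \ref{l:convex} is a space-time version of that idea, with a different construction.

Because of cold regions, this estimate improves the integrability of $\vr$ only outside a small set of times. That does not suffice for the commutator estimates behind the effective viscous flux identity of Lions \cite{Lions}. In Section \ref{s:lag} we therefore construct Lipschitz test functions that are almost constant along the flow. They combine Lipschitz truncation \cite{AF} with the flow estimate of Crippa and De Lellis \cite{CD}, and the inertial term then requires only the equi-integrability of the kinetic energy. The compactness of $Z$ follows by a temperature-weighted form of Feireisl's argument \cite{F01}; a similar use of Young measures appears in \cite{LZ}. The composition need not be compact, since $\vr$, $Z$ and $W$ are linear in $(R,Q)$.

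Two questions remain open. Our density estimate is too weak to control the kinetic energy in three dimensions. For $a=0$, we do not cover constant conductivity, and we do not identify the entropy flux and production on the vacuum.

\section{Approximate solutions}\label{s:app}

\subsection{Regularized problem}
We prove both theorems together. \emph{Case I} refers to the assumptions of Theorem \ref{t:1}, and \emph{Case II} to those of Theorem \ref{t:2}. Fix an integer $n\ge1$. In \eqref{pes} we replace $a$ by $a_n$, where $a_n=a$ in Case I and $a_n=1/n$ in Case II. We put
\[
P=p+Z^2/n,\qquad \vSig=\vS-P\vI .
\]
Let $X_1\subset X_2\subset\dots$ be finite-dimensional subspaces of $C_c^\infty(\Omega;\R^2)$ whose union is dense in $C^1_c(\Omega;\R^2)$ for the $C^1$ norm.

By truncation and mollification we choose smooth data $R_{0,n},Q_{0,n},\theta_{0,n}>0$ on $\overline\Omega$ and $\vu_{0,n}\in\bigcup_jX_j$, with $\theta_{0,n}$ constant near $\partial\Omega$. We require that the initial values of $R,Q,\vr\vu,\vr|\vu|^2,e,s$ converge in $L_1(\Omega)$ to those given by \eqref{data}, and that $n^{-1}\|Z_{0,n}\|_2^2\to0$. The conditions involving $1/n$ are met by letting the approximation proceed slowly.

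We penalize strain rates larger than $n$; a related device is used in \cite{FLM}. The function $\vv\mapsto\|(|\vD(\vv)|-n)_+\|_2$ is convex on $X_j$, vanishes at zero, and has a positive minimum on the sphere $\|\vD(\vv)\|_\infty=n+1$. Hence there is $C_{j,n}\ge1$ such that
\begin{equation}\label{norms}
\|\vD(\vv)\|_\infty\le n+1+C_{j,n}\|(|\vD(\vv)|-n)_+\|_2\qquad\text{for }\vv\in X_j .
\end{equation}
We set
\[
\vT=jC_{j,n}^2\,(|\vD(\vu)|-n)_+\frac{\vD(\vu)}{|\vD(\vu)|},\qquad q(t)=\frac1{|\Omega|}\int_\Omega\vT:\vD(\vu).
\]
The regularized problem consists of the two continuity equations and of
\begin{align}
&\frac d{dt}\int_\Omega\vr\vu\cdot\vv=\int_\Omega(\vr\vu\otimes\vu-\vSig-\vT):\nabla\vv\quad\text{for all }\vv\in X_j,\qquad\vu(t)\in X_j,\label{gal}\\
&\pt e+\Div(e\vu)-\Div(\kappa(\theta)\nabla\theta)=\vS:\vD(\vu)-p\Div\vu+q,\qquad\partial_{\mathbf n}\theta=0.\label{heat}
\end{align}

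Local solvability is standard, compare \cite[Section 3.4]{FN}. Given $\vu\in C([0,T];X_j)$, the characteristics give positive densities that are smooth in $x$. The left-hand side of \eqref{heat} is then uniformly parabolic for the unknown $\int_0^\theta\kappa$. By comparison with ordinary differential equations, $\theta$ stays between two positive constants. These depend only on the data, on $T$, on the bounds for the densities, and on $\int_0^T(\|\vD(\vu)\|_\infty^2+q)\,dt$. So \eqref{heat} has a unique strong solution, which depends continuously on $\vu$; see \cite{LSU}. Schauder's theorem applied to \eqref{gal} gives a local solution.

\subsection{Preliminary estimates}
Testing \eqref{gal} with $\vu$ and dividing \eqref{heat} by $\theta$, we obtain
\begin{gather}
\frac d{dt}\int_\Omega\Big(\frac12\vr|\vu|^2+e+\frac{Z^2}n\Big)=0,\label{en:n}\\
\pt s+\Div(s\vu)-\Div(\kappa(\theta)\nabla\log\theta)=\sigma+q/\theta .\label{ent:n}
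\end{gather}

\begin{lem}\label{l:bounds}
Let $\omega(t)=1+\|\sigma(t)\|_1$. With constants independent of $n$, $j$ and $t$,
\begin{gather}
\int_\Omega\big(\vr|\vu|^2+P+e+Z|\log Z|+Z|\log\theta|\big)(t)\le C,\qquad
\int_0^\infty\!\!\int_\Omega\big(\sigma+\vT:\vD(\vu)\big)\le C,\label{b1}\\
\|\log\theta\|^2_{W^1_2}+\|\kappa(\theta)\nabla\log\theta\|_1\le C\omega,\qquad \|\nabla\vu\|_{8/5}+\|\vS\|_{4/3}\le C\omega^{3/4}.\label{b2}
\end{gather}
In Case I, $\|\theta\|_4\le C$ and $\|\nabla\vu\|_{8/5}+\|\kappa(\theta)\nabla\log\theta\|_{8/7}\le C\omega^{1/2}$. In Case II, $\|\theta\|_r^\beta\le C_r\omega$ for all $r<\infty$.
\end{lem}

\begin{proof}
We have $s\le C(1+e)-W(\log\theta)_--Z(\log Z)_+$. So \eqref{en:n} and the integral of \eqref{ent:n} give the first bound in \eqref{b1} and $\iint(\sigma+q/\theta)\le C$.

The mass is conserved and positive, and $Z\log Z$ is bounded in $L_1$. Hence $Z\ge C^{-1}$ on a set of measure at least $C^{-1}$. By Chebyshev's inequality, $|\log\theta|\le C$ on half of this set. Thus $\int_\Omega\theta^{-1}\ge C^{-1}$, which completes \eqref{b1}. The same fact lets us apply Poincar\'e's inequality to $\log\theta$ and, in Case II, to $\theta^{\beta/2}$. This gives the bounds on the temperature.

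Finally, $\vS:\vD(\vu)\ge\frac23\mu|\vD(\vu)|^2$, and therefore
\[
|\vD(\vu)|^2\le C\sigma\theta/\mu,\qquad|\vS|^2\le C\sigma\mu\theta,\qquad|\kappa\nabla\log\theta|^2\le\sigma\kappa .
\]
The remaining estimates follow from the inequalities of H\"older and Korn.
\end{proof}

All norms on $X_j$ are equivalent, so \eqref{b2} keeps the densities between positive constants on finite time intervals. Then \eqref{en:n} bounds $\vu$ in $X_j$, and the solution is global. Since $\vT:\vD(\vu)\ge n|\vT|$, we also have
\begin{equation}\label{Tsmall}
\int_0^\infty\|\vT\|_1\,dt\le C/n .
\end{equation}

\subsection{Limit in the Galerkin dimension}
For Lipschitz fields $\vphi$ with compact support in $(0,\infty)\times\Omega$ we write
\[
\CN(\vphi)=\iint\vr\vu\cdot(\pt\vphi+\vu\cdot\nabla\vphi)-\vSig:\nabla\vphi .
\]

\begin{prop}\label{p:gal}
Fix $n$. On each $\Omega_T$ the functions $R_j,Q_j,\theta_j$ lie between positive constants independent of $j$. Along a subsequence they converge almost everywhere, and $\vu_j$ converges strongly in $L_2(0,T;W^1_2(\Omega))$. The limit solves the continuity equations and satisfies
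\begin{equation}\label{mom:n}
|\CN(\vphi)|\le\frac Cn\|\nabla\vphi\|_{L_\infty},
\end{equation}
with $C$ independent of $n$.
\end{prop}

\begin{proof}
\emph{Step 1: velocity and temperature.} By \eqref{norms} and \eqref{b1},
\[
\|\vD(\vu_j)\|_\infty\le n+1+g_j(t),\qquad\int_0^\infty g_j^2\,dt\le C/j .
\]
This gives the two-sided bounds for the densities, and then for $\theta_j$. Thus $\theta_j$ is bounded in $L_2(0,T;W^1_2)$, and $\vu_j$ is bounded in $L_\infty(0,T;L_2)\cap L_2(0,T;W^1_4)$.

We pass to weak limits and denote weak limits of nonlinear expressions by a bar. By \eqref{b1}, $(|\vD(\vu_j)|-n)_+\to0$ in $L_2$, so $|\vD(\vu)|\le n$. By the equations, $R_j,Q_j,e_j$ and $\vr_j\vu_j$ are compact in time. Lemma \ref{a:prod} shows that the continuity equations hold in the limit and that $\iint\vr_j|\vu_j-\vu|^2\to0$. It also gives
\[
0=\overline{e\theta}-\overline e\,\theta=W\big(\overline{\theta^2}-\theta^2\big)+a_n\big(\overline{\theta^5}-\overline{\theta^4}\,\theta\big).
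\]
Both terms on the right are nonnegative. Hence $\vu_j$ and $\theta_j$ converge strongly in $L_2(\Omega_T)$.

\emph{Step 2: kinetic energy.} Let $\vm=\vr\vu$, and let the measure $\lambda$ be the weak limit of $\|\vT_j(t)\|_1\,dt$. Fix $h>0$. For almost every $t$ and all $\vv\in C^1_c(\Omega)$, \eqref{gal} yields
\begin{equation}\label{step}
\int_\Omega(\vm(t+h)-\vm(t))\cdot\vv+\int_t^{t+h}\!\!\int_\Omega(\overline\vSig-\vr\vu\otimes\vu):\nabla\vv\ge-\|\vD(\vv)\|_\infty\,\lambda([t,t+h]).
\end{equation}
This extends to all $\vv\in\mathring W^1_2(\Omega)$ with bounded $\vD(\vv)$. Indeed, such a field, extended by zero, is continuous by Korn's inequality. Take a partition of unity $\zeta_i$ near $\overline\Omega$, and let $\vv_i^\ep$ be a mollification of a small inward translate of $\vv$ in the $i$-th chart. Then $\vv^\ep=\sum\zeta_i\vv_i^\ep$ has compact support in $\Omega$ and tends to $\vv$ in $W^1_2$. Since $\sum\nabla\zeta_i=0$, we have $\limsup\|\vD(\vv^\ep)\|_\infty\le\|\vD(\vv)\|_\infty$.

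Let a prime denote evaluation at $t+h$, and take $\vv=\frac12(\vu+\vu')$ in \eqref{step}. We have
\[
2(\vm'-\vm)\cdot\vv=\vr'|\vu'|^2-\vr|\vu|^2+(\vr'-\vr)\,\vu\cdot\vu' .
\]
By the continuity equation, the last term integrates to $\int_t^{t+h}\!\int_\Omega\vm(\tau)\cdot\nabla(\vu\cdot\vu')\,dx\,d\tau$. Divide \eqref{step} by $h$, integrate over $t\in(t_1,t_2)$ and let $h\to0$. The convective terms cancel, and for almost all $t_1<t_2$ we obtain
\[
\Big[\frac12\int_\Omega\vr|\vu|^2\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int_\Omega\overline\vSig:\vD(\vu)\ge-n\,\lambda([t_1,t_2]).
\]
For the Galerkin solution the same expression equals $-\iint\vT_j:\vD(\vu_j)\le-n\iint|\vT_j|$. Along a subsequence the kinetic energies converge for almost every $t$. Therefore
\begin{equation}\label{minty}
\limsup_j\int_{t_1}^{t_2}\!\!\int_\Omega\vSig_j:\vD(\vu_j-\vu)\le0 .
\end{equation}

\emph{Step 3: densities.} Put $y(t)=\limsup_j\big(\|R_j-R\|_2^2+\|Q_j-Q\|_2^2\big)(t)$. We use \eqref{minty}, the coercivity of $\vS$ and the strong convergence of $\theta_j$, and then let $t_1\to0$. This gives
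\begin{equation}\label{Dy}
\limsup_j\int_0^t\|\vD(\vu_j-\vu)\|_2^2\le C\int_0^ty .
\end{equation}
By Theorem \ref{a:DL}, $\frac d{dt}\int R^2=-\int R^2\Div\vu$, and the same holds for $R_j$. Since $R_j(t)\rightharpoonup R(t)$ for each $t$, it follows that
\[
\|R_j-R\|_2^2(t)=-\int_0^t\!\!\int_\Omega\Big[(R_j^2-R^2)\Div(\vu_j-\vu)+(R_j-R)^2\Div\vu\Big]+o(1).
\]
The same identity holds for $Q$. With \eqref{Dy} we get $y(t)\le C\int_0^ty$. Hence $y=0$, and the strong convergences follow. Finally, \eqref{gal} and \eqref{Tsmall} give \eqref{mom:n} for smooth $\vphi$, and mollification extends it to Lipschitz $\vphi$.
\end{proof}

\section{Estimate of the density}\label{s:dens}

\subsection{Convex test functions}
For a convex function $\Phi(t,x)$ we write $D^2\Phi$ for its Hessian in all three variables, which exists almost everywhere.

\begin{lem}\label{l:convex}
Let $B\subset\R\times\R^2$ be a ball. There is $C=C(B)$ with the following property. If $H\ge C$, $0\le f\in C_c(B)$ and $\int f\le1$, then there is a convex function $\Phi$ on $2B$ such that $|\Phi|\le C$, $0\le\nabla^2\Phi\le H\vI$, and at almost every point of $B$
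\begin{equation}\label{alt}
\Delta\Phi\ge H/2\qquad\text{or}\qquad\det D^2\Phi\ge f/4 .
\end{equation}
Here $\nabla^2$ and $\Delta$ act on $x$ only.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the set of functions $F$ on $3B$ with $0\le F\le\max f$ and $\int F\le1$. For $F\in\mathcal K$, let $\psi$ be the convex solution of $\det D^2\psi=F$ in $3B$ that vanishes on the boundary (Theorem \ref{a:MA}). Then $-C\le\psi\le0$. Define
\[
\widetilde F(t,y)=f\big(t,y+H^{-1}\nabla\psi(t,y)\big).
\]
The map $y\mapsto y+H^{-1}\nabla\psi(t,y)$ has a $1$-Lipschitz inverse, so $\widetilde F\in\mathcal K$. If $F_i\rightharpoonup F$, then $\psi_i\to\psi$ locally uniformly, and so $\nabla\psi_i\to\nabla\psi$ almost everywhere. Thus $F\mapsto\widetilde F$ is continuous and compact in $L_2$. By Schauder's theorem we may fix $F$ with $\widetilde F=F$.

For $(t,x)\in2B$ put
\[
\Phi(t,x)=\min\Big\{\psi(t,y)+\frac H2|x-y|^2:\ (t,y)\in\overline{3B}\Big\}.
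\]
This function is convex and bounded, and $\Phi-\frac H2|x|^2$ is concave in $x$. The minimizer $Y(t,x)$ satisfies $|x-Y|^2\le2C/H$, so it is interior when $H$ is large. Moreover, $Y=x-H^{-1}\nabla\Phi$. Every subgradient of $\Phi$ at $z=(t,x)$ is a subgradient of $\psi$ at $w(z)=(t,Y(z))$.

Let $A$ be the set of points of $B$ at which $\Phi$ is twice differentiable and $\Delta\Phi<H/2$. On $A$ we have $\det\nabla Y\ge1/4$. The map $Y(t,\cdot)$ is Lipschitz, so by the area formula on time slices, $w^{-1}(N)\cap A$ is null whenever $N$ is null. Hence for almost every $z\in A$ the function $\psi$ is twice differentiable at $w(z)$, and
\[
\det D^2\psi(w(z))=\widetilde F(w(z))=f(z).
\]
Differentiating the relation between the subgradients gives $D^2\Phi(z)=D^2\psi(w(z))\,Dw(z)$. Since $\det Dw=\det\nabla Y$, this proves \eqref{alt}.
\end{proof}

\subsection{Pressure estimate}
From now on constants may depend on $T$, but not on $n$.

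\begin{prop}\label{p:tail}
The limit obtained in Proposition \ref{p:gal} satisfies
\begin{equation}\label{tail}
\iint_{\Omega_T\cap\{\vr>k\}}P\le C\big(k^{-1/24}+n^{-1}\big)\qquad\text{for all }k\ge1 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{l:bounds}, the functions $\vr$, $\vr|\vu|^2$ and $P$ are bounded in $L_\infty(0,T+1;L_1)$, and $\vS$ is bounded in $L_{4/3}(\Omega_{T+1})$. We may assume that $k$ is large.

\emph{The boundary layer.} Let $d$ be the distance to $\partial\Omega$ and let $\ell$ be small. Fix a smooth cut-off $\chi(d)$ which equals $1$ near $\partial\Omega$ and is supported where $d$ is $C^2$. Let $\eta(t)$ have compact support in $(0,T+1)$, with $0\le\eta\le1$, $\eta=1$ on $[\ell,T]$ and $\int|\eta'|=2$. In \eqref{mom:n} take
\[
\vphi=\eta(t)\min\{d/\ell,1\}\,\chi(d)\nabla d .
\]
This is legitimate after replacing $d/\ell$ by $(d-\ep)_+/\ell$ and letting $\ep\to0$. We have
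\[
(\vr\vu\otimes\vu+P\vI):\nabla\vphi\ge\ell^{-1}\eta P\,\one_{\{d<\ell\}}-C(\vr|\vu|^2+P),
\]
together with $\|\nabla\vphi\|_{L_4}\le C\ell^{-3/4}$ and $|\nabla\vphi|\le C/\ell$. The initial layer $\{t<\ell\}$ contributes at most $C\ell$ to $\iint P$. Hence
\begin{equation}\label{layer}
\iint_{\Omega_T\cap(\{d<\ell\}\cup\{t<\ell\})}P\le C(\ell^{1/4}+n^{-1}).
\end{equation}

\emph{The interior.} Let $\zeta\in C_c^\infty(\Omega_{T+1})$ satisfy $0\le\zeta\le1$ and $|\nabla_{t,x}\zeta|\le C/\ell$, with $\zeta=1$ on $[\ell,T]\times\{d\ge\ell\}$. The matrix
\[
\vA=\begin{pmatrix}\vr&\vr\vu^T\\ \vr\vu&\vr\vu\otimes\vu+P\vI\end{pmatrix}
\]
is positive definite and bounded in $L_1$, and $\det\vA=\vr P^2$. Take a ball $B\supset\overline{\Omega_{T+1}}$, a function $\Phi$ from Lemma \ref{l:convex}, and its mollification $\Phi_\ep$. By convexity, $|\nabla_{t,x}\Phi_\ep|\le C$ on $B$ and $\int_B\Delta\Phi_\ep\le C$. Since $0\le\nabla^2\Phi_\ep\le H\vI$, it follows that $\|\nabla^2\Phi_\ep\|_{L_4(B)}\le CH^{3/4}$.

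We test the continuity equation with $\zeta\pt\Phi_\ep$, take $\vphi=\zeta\nabla\Phi_\ep$ in \eqref{mom:n}, and add the results. With $\ell=H^{-1/2}$ this gives
\[
\iint\zeta\,\vA:D^2\Phi_\ep\le C\big(H^{3/4}+H/n\big).
\]
The integrand is nonnegative, so Fatou's lemma gives the same bound for $D^2\Phi$. We have $\vA:D^2\Phi\ge P\Delta\Phi$. By the inequality of arithmetic and geometric means, we also have $\vA:D^2\Phi\ge3(\vr P^2\det D^2\Phi)^{1/3}$. Therefore \eqref{alt} yields
\[
\iint\zeta\min\big\{\tfrac12HP,\ (\vr P^2f)^{1/3}\big\}\le C\big(H^{3/4}+H/n\big).
\]
By approximation, this holds for every measurable $f\ge0$ with $\int f\le1$. We choose
\[
f=H^3\frac P\vr\,\one_{\Omega_{T+1}\cap\{\vr>k\}},\qquad H^3=k/C_1,
\]
where $C_1$ is the bound for $\iint_{\Omega_{T+1}}P$. Then $\iint_{\{\vr>k\}}\zeta P\le C(H^{-1/4}+n^{-1})$. Together with \eqref{layer} this proves \eqref{tail}.
\end{proof}

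\subsection{Bounds for nonlinear terms}
We now return to the smooth Galerkin solutions. For each $n$ we choose $j=j(n)\ge n$ so large that two conditions hold on $\Omega_n$. First, $\vr_j\vu_j$, $\vr_j\vu_j\otimes\vu_j$, $\vS_j$ and $P_j$ are within $1/n$ in $L_1$ of their limits. Second, the integral of $P_j$ over $\{|\vr_j-\vr|>1\}$ is at most $1/n$. This is possible by Proposition \ref{p:gal}.

We denote this Galerkin solution by $(R_n,Q_n,\vu_n,\theta_n)$. For each $T$ and all large $n$ it satisfies \eqref{tail}, as well as
\begin{equation}\label{mom:nn}
|\CN_n(\vphi)|\le\frac Cn\|\nabla_{t,x}\vphi\|_{L_\infty}\qquad\text{for $\vphi$ supported in }\Omega_T .
\end{equation}

\begin{lem}\label{l:equi}
The sequences $\vr_n|\vu_n|^2$, $P_n$, $e_n$, $s_n$ and $s_n\vu_n$ are equi-integrable on $\Omega_T$, and $Z_n^2/n\to0$ in $L_1(\Omega_T)$.
\end{lem}

\begin{proof}
We drop the index $n$. By \eqref{tail}, $\iint Z^2/n\le Ck^2/n+C(k^{-1/24}+n^{-1})$ for every $k$, which gives the last claim. Let $\ep=1/48$. Summing \eqref{tail} over dyadic $k\le n^{24}$, we see that
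\begin{equation}\label{omega}
\widetilde\omega(t)=\omega(t)+\int_{\{\vr\le n^{24}\}}P\vr^\ep\,dx\qquad\text{is bounded in }L_1(0,T).
\end{equation}
Since $\int_\Omega\vr^2\le Cn$, we also have $\int_{\{\vr>n^{24}\}}\vr^{1+\ep}\le C$ at all times.

Consider first the times at which $\widetilde\omega(t)\le M$. By \eqref{b2} and Trudinger's inequality \eqref{trud}, both $\theta$ and $1/\theta$ are bounded in every $L_r(\Omega)$, $r<\infty$. Since $P\ge C^{-1}\vr\theta$, H\"older's inequality then bounds $\vr$ in $L_{1+\ep/2}$. It also bounds $\vD(\vu)$ in $L_r$ for all $r<2$, so $\vu$ is bounded in every $L_r$, $r<\infty$. Hence $\vr|\vu|^2$, $p$, $e$, $s$ and $s\vu$ are bounded in $L_{1+\ep/4}(\Omega)$ by a constant that depends only on $M$.

For the remaining times, note that $\int_{\{\widetilde\omega>M\}}\widetilde\omega^{3/4}\,dt\le CM^{-1/4}$. So it suffices to bound each of these functions in $L_1(\Omega)$ by $C\widetilde\omega^{3/4}$. In view of \eqref{b1}, only $s\vu$ needs an argument. We have
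\[
\|s\vu\|_1\le C\|a_n\theta^3\|_{4/3}\|\vu\|_4+C\|\vr|\vu|^2\|_1^{1/2}\Big(\int_\Omega\vr\log^2\theta+\vr\log^2Z\Big)^{1/2}.
\]
The first term is at most $C\omega^{3/4}$. From $xy\le x\log(1+x)+e^y$ and \eqref{trud} we get
\[
\int_\Omega\vr\log^2\theta\le C\|\log\theta\|_{W^1_2}^2\le C\omega .
\]
On the set $\{2<\vr\le n^{24}\}$ there are two possibilities. If $\theta\ge\vr^{-\ep/2}$, then $\vr\log^2\vr\le CP\vr^\ep$. Otherwise $\log\vr\le C|\log\theta|$. Outside this set, $\vr\log^2Z$ is bounded in $L_1$. Thus $\int_\Omega\vr\log^2Z\le C\widetilde\omega$, and the proof is complete.
\end{proof}

\section{Test functions in Lagrangian coordinates}\label{s:lag}

Let $b\in\CB$ and $b_n=b(Z_n)$. Then $\pt b_n+\Div(b_n\vu_n)=-b^\sharp(Z_n)\Div\vu_n$. Along a subsequence, $b_n(t)\rightharpoonup\bar b(t)$ in $L_4(\Omega)$, uniformly for $t$ in bounded intervals, and $\vu_n\rightharpoonup\vu$. By Lemma \ref{a:prod},
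\begin{equation}\label{bbar}
\pt\bar b+\Div(\bar b\vu)=-\overline{b^\sharp(Z)\Div\vu},\qquad\bar b(0)=b(Z_0).
\end{equation}
So Theorem \ref{a:DL} gives $\bar b\in C([0,\infty);L_1(\Omega))$. The next lemma replaces the usual test function $\nabla\Delta^{-1}(b_n-\bar b)$.

\begin{lem}\label{l:test}
For every $\Lambda\ge1$ there are Lipschitz fields $\vphi_n:\Omega_T\to\R^2$ such that, as $n\to\infty$,
\begin{gather}
\|\vphi_n\|_{L_\infty}\to0,\qquad|\nabla\vphi_n|\le C\Lambda,\qquad n^{-1}\|\pt\vphi_n\|_{L_\infty}\to0,\label{T1}\\
\iint_{\Omega_T}\vr_n|\vu_n|\,|\pt\vphi_n+\vu_n\cdot\nabla\vphi_n|\to0 .\label{T2}
\end{gather}
Moreover, the error $E_n=|\Div\vphi_n-(b_n-\bar b)|+|\curl\vphi_n|$ satisfies
\begin{equation}\label{T3}
\limsup_n\iint_{\Omega_T}E_n\le C_r\Lambda^{-r}\qquad\text{for every }r<\infty .
\end{equation}
The constants do not depend on $\Lambda$.
\end{lem}

\begin{proof}
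Let $\vpsi_n=\nabla\Delta^{-1}[(b_n-\bar b)\one_\Omega]$, where $\Delta^{-1}$ is the Newtonian potential in $\R^2$. The matrix $\nabla\vpsi_n$ is symmetric, has trace $b_n-\bar b$ in $\Omega$, and is bounded in $L_r(\R^2)$ for $1<r<\infty$, uniformly in time. The operator $\nabla\Delta^{-1}$ is compact from $L_4(\Omega)$ to $C(\overline\Omega)$. Hence $\delta_n=\sup_{\Omega_{T+1}}|\vpsi_n|\to0$. For large $n$ we put
\[
\tau=(\delta_n+1/n)^{1/2},\qquad L=|\log\tau|^{1/4},\qquad t_i=i\tau,\qquad I_i=[t_i,t_i+2\tau],
\]
where $0\le i\le T/\tau$. We drop the index $n$ and extend $\vu$ by zero.

\emph{Step 1: good trajectories.} Let $X_i(t,y)$ be the flow of $\vu$ with $X_i(t_i,y)=y$. Let $g=C\mathcal M|\nabla\vu|$, with $C$ so large that $|\nabla\vu|+|\Div\vu|\le g$ and
\[
|\vu(t,x)-\vu(t,x')|\le|x-x'|\,\big(g(t,x)+g(t,x')\big);
\]
see \eqref{haj}. By \eqref{b2}, $g$ is bounded in $L_1(\Omega_{T+1})$. Define
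\[
A_i=\Big\{y\in\Omega:\ \int_{I_i}g(t,X_i(t,y))\,dt\le\sqrt\tau\Big\}.
\]
For $y,y'\in A_i$ and $t\in I_i$, Gronwall's lemma gives
\begin{equation}\label{flow}
|y-y'|\le2|X_i(t,y)-X_i(t,y')|,\qquad|\nabla X_i-\vI|\le C\sqrt\tau,\qquad\Big|\log\frac{Z(t,X_i)}{Z(t_i,y)}\Big|\le\sqrt\tau .
\end{equation}
For $y\notin A_i$, stop the trajectory when the integral of $g$ reaches $\sqrt\tau$. Up to that time the Jacobian is at least $1/2$. Changing variables, we get $\sqrt\tau\,|\Omega\setminus A_i|\le2\int_{I_i}\|g\|_1\,dt$.

Let $m_i(\cdot,y)$ be the uncentred maximal function, in the time variable, of $|\vu(\cdot,X_i(\cdot,y))|\one_{I_i}$. Put
\[
\Gamma_i=\{(t,X_i(t,y)):\ t\in I_i,\ y\in A_i,\ m_i(t,y)\le L\}.
\]
The complement of $\Gamma_i$ in $I_i\times\Omega$ is $B_i'\cup B_i''$. Here $B_i'$ consists of the trajectories with $y\notin A_i$, and $B_i''$ of the remaining points, at which $m_i>L$. We claim that
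\begin{equation}\label{bad}
\sum_i|B_i'|\le C\sqrt\tau,\qquad\sum_i|B_i''|\le\frac CL,\qquad\sum_i\iint_{B_i''}\vr\le\frac C{L^2}.
\end{equation}
The first bound holds because $|\Omega\setminus X_i(t,A_i)|\le|\Omega\setminus A_i|+\sqrt\tau|\Omega|$. The second follows from the weak $L_1$ maximal inequality on each trajectory, since the Jacobian is between $1/2$ and $2$ on $A_i$. For the third we use the $L_2$ maximal inequality and the conservation of mass:
\[
\iint_{B_i''}\vr\le\frac C{L^2}\int_\Omega\vr(t_i,y)\int_{I_i}|\vu(t,X_i(t,y))|^2\,dt\,dy=\frac C{L^2}\int_{I_i}\int_\Omega\vr|\vu|^2 .
\]

\emph{Step 2: construction.} By \eqref{haj}, $\vpsi_n(t_i,\cdot)$ is $C\Lambda$-Lipschitz outside the set
\[
N_i=\{y\in\Omega:\ \mathcal M|\nabla\vpsi_n|(t_i,y)>\Lambda\},\qquad|N_i|\le C_r\Lambda^{-r}.
\]
We extend it from $\Omega\setminus N_i$ to a $C\Lambda$-Lipschitz field $\vw_i$ with $|\vw_i|\le C\delta_n$. On $\Gamma_i$ we define
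\begin{equation}\label{wi}
\widetilde\vw_i(t,X_i(t,y))=\vw_i(y).
\end{equation}
Let $(t,x)$ and $(t',x')$ be points of $\Gamma_i$ with labels $y$ and $y'$. Since $|X_i(t',y)-x|\le L|t-t'|$, the first inequality in \eqref{flow} gives $|y-y'|\le2(|x-x'|+L|t-t'|)$. Hence $\widetilde\vw_i$ extends to $I_i\times\Omega$ with
\[
|\widetilde\vw_i|\le C\delta_n,\qquad|\nabla\widetilde\vw_i|\le C\Lambda,\qquad|\pt\widetilde\vw_i|\le C\Lambda L .
\]
Two Lipschitz functions have the same derivatives almost everywhere on the set where they agree. So \eqref{wi} and \eqref{flow} give, almost everywhere on $\Gamma_i$,
\begin{equation}\label{onG}
\pt\widetilde\vw_i+\vu\cdot\nabla\widetilde\vw_i=\mathbf 0,\qquad|\nabla\widetilde\vw_i(t,X_i(t,y))-\nabla\vw_i(y)|\le C\Lambda\sqrt\tau .
\end{equation}
Let $\eta_i$ be the hat function of height one supported in $I_i$, so that $\sum\eta_i=1$ on $[\tau,T]$. We set $\vphi_n=\sum_i\eta_i(t)\widetilde\vw_i$. Since $\delta_n/\tau\to0$ and $L\le(\log n)^{1/4}$, \eqref{T1} holds.

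\emph{Step 3: the inertial term.} By \eqref{onG}, the integral in \eqref{T2} is at most
\[
\frac{C\delta_n}\tau+C\Lambda\sum_i\iint_{B_i'\cup B_i''}\big(L\vr|\vu|+\vr|\vu|^2\big).
\]
The intervals $I_i$ have bounded overlap. So \eqref{bad} and Lemma \ref{l:equi} show that $\sum_i\iint_{B_i'\cup B_i''}\vr|\vu|^2\to0$. The $L\log L$ bound on the density gives $\sum_i\iint_{B_i'}\vr\le C/|\log\tau|\le C/L^2$. Together with the last estimate in \eqref{bad}, this yields
\[
L\sum_i\iint_{B_i'\cup B_i''}\vr|\vu|\le C\Big(\sum_i\iint_{B_i'\cup B_i''}\vr|\vu|^2\Big)^{1/2}\to0 .
\]
This proves \eqref{T2}.

\emph{Step 4: divergence and curl.} Since $E_n\le C\Lambda$, the strip $\{t<\tau\}$ and the sets $B_i',B_i''$ do not contribute to \eqref{T3} in the limit. The points of $\Gamma_i$ with $y\in N_i$ contribute at most $C_r\Lambda^{1-r}$ in total. At almost every other point of $\Gamma_i$, by \eqref{onG}, the matrix $\nabla\widetilde\vw_i$ is within $C\Lambda\sqrt\tau$ of a symmetric matrix with trace $(b_n-\bar b)(t_i,y)$.

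By \eqref{flow}, $|b_n(t,X_i)-b_n(t_i,y)|\le C\sqrt\tau$. It remains to check that
\[
\sum_i\iint_{\Gamma_i}|\bar b(t,X_i)-\bar b(t_i,y)|\to0 .
\]
This is clear for a uniformly continuous $\bar b$, because $|X_i-y|\le2\tau L\to0$ on $\Gamma_i$. The general case follows by approximating $\bar b$ in $C([0,T+1];L_1(\Omega))$, since the Jacobian is between $1/2$ and $2$. As $r$ is arbitrary, \eqref{T3} follows.
\end{proof}

\section{Global existence}

\subsection{Compactness of the velocity and the temperature}
We pass to a subsequence along which $(R_n,Q_n,\vu_n,\log\theta_n,\nabla\vu_n,\nabla\log\theta_n)$ generates a Young measure on $(0,\infty)\times\Omega$; see \cite{Ball}. At almost every point we regard it as the law of a random vector. We mark its components with a hat and write $\av{\cdot}$ for the expectation. In particular, $\hat d$ is the variable that corresponds to $\Div\vu_n$. The weak limit of an equi-integrable continuous function of the sequence is the expectation of that function. We define
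\[
R=\av{\hat R},\qquad Q=\av{\hat Q},\qquad\vu=\av{\hat\vu},\qquad\log\theta=\av{\log\hat\theta}.
\]
These functions have the regularity of the velocity and temperature required in Definition \ref{def}, and $\av{\hat d}=\Div\vu$. On $\{Z=0\}$ we have $\hat R=\hat Q=0$ almost surely.

\begin{lem}\label{l:theta}
At almost every point, $(\hat R,\hat Q)$ is independent of $(\hat\vu,\hat\theta)$. On $\{Z>0\}$ we have $\hat\vu=\vu$ and $\hat\theta=\theta$ almost surely. In Case I, $\hat\theta=\theta$ also on $\{Z=0\}$.
\end{lem}

\begin{proof}
Let $F_1,F_2\in C^1_c$. Then $F_1(R_n,Q_n)$ is compact in time, and $F_2(\vu_n,\log\theta_n)$ is bounded in $L_1(0,T;W^1_1)$. So Lemma \ref{a:prod} gives the independence.

By \eqref{gal} and \eqref{Tsmall}, $\vr_n\vu_n$ is compact in time. By \eqref{ent:n} and Lemmas \ref{l:bounds} and \ref{l:equi}, so is $s_n$. We apply Lemma \ref{a:prod} to their products with $\vu_n/\sqrt{1+|\vu_n|^2}$ and $\arctan\log\theta_n$, respectively. Using the independence, we find
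\begin{gather*}
\vr\,\big\langle(\hat\vu-\vu)\cdot\hat\vu/\sqrt{1+|\hat\vu|^2}\big\rangle=0,\\
W\Cov(\log\hat\theta,\arctan\log\hat\theta)+\tfrac43a\Cov(\hat\theta^3,\arctan\log\hat\theta)=0,
\end{gather*}
where the last term is absent in Case II. The claim follows by strict monotonicity.
\end{proof}

Fatou's lemma, applied to \eqref{b1} and \eqref{omega}, now shows that
\begin{equation}\label{fatou}
\iint_{\Omega_T\cap\{Z>0\}}\Big(\frac{\mu(\theta)}\theta\av{\hat d^{\,2}}+\theta\av{\hat Z^{49/48}}\Big)<\infty .
\end{equation}

\subsection{Effective viscous flux}
\begin{prop}\label{p:flux}
For every $b\in\CB$, almost everywhere on $\{Z>0\}$,
\begin{equation}\label{flux}
(2\mu+\nu)(\theta)\,\Cov\big(\hat d,b(\hat Z)\big)=\theta\,\Cov\big(\hat Z,b(\hat Z)\big).
\end{equation}
\end{prop}

\begin{proof}
Fix $\Lambda$, and take $\vphi=\zeta\vphi_n$ in \eqref{mom:nn} with $\zeta\in C_c^\infty(\Omega_T)$. By \eqref{T1} and \eqref{T2}, $\vSig_n:\nabla\vphi_n\to0$ in the sense of distributions.

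Write $\mu_n=\mu(\theta_n)$, $\nu_n=\nu(\theta_n)$ and $F_n=(2\mu_n+\nu_n)\Div\vu_n-P_n$. Then
\begin{gather*}
\vSig_n:\nabla\vphi_n=F_n\Div\vphi_n+\mu_n\curl\vu_n\curl\vphi_n+2\mu_nJ_n,\\
J_n=\nabla\vu_n^T:\nabla\vphi_n-\Div\vu_n\Div\vphi_n=\Div\big(\vphi_n\cdot\nabla\vu_n-\vphi_n\Div\vu_n\big).
\end{gather*}
By \eqref{T1}, $J_n\to0$ in the sense of distributions. In Case II, $\mu_n$ is constant. In Case I, $J_n$ is bounded in $L_{8/5}(\Omega_T)$ and $\mu_n$ converges strongly in $L_3(\Omega_T)$. So $\mu_nJ_n\to0$ in the sense of distributions in both cases.

Let $Y_n=|F_n|+2\mu_n|\nabla\vu_n|$, which is equi-integrable. Up to a term that tends to zero in distributions, $F_n(b_n-\bar b)$ is bounded in absolute value by $Y_nE_n$. For every $\lambda>0$ we have $Y_nE_n\le\lambda E_n+C\Lambda(Y_n-\lambda)_+$. If $\bar E_\Lambda$ is a weak limit point of $E_n$, it follows that
\[
\big|\Cov(\hat F,b(\hat Z))\big|\le\lambda\bar E_\Lambda+C\Lambda\lambda^{-1/48}\av{\hat Y^{49/48}}\qquad\text{a.e.}
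\]
On $\{Z>0\}$ the last expectation is finite almost everywhere, by Lemma \ref{l:theta}, \eqref{b2} and \eqref{fatou}. We take $\lambda=\Lambda^{96}$ and let $\Lambda\to\infty$. By \eqref{T3}, $\lambda\bar E_\Lambda\to0$ in $L_1(\Omega_T)$. So the covariance vanishes on $\{Z>0\}$. There $\hat F=(2\mu+\nu)(\theta)\hat d-\theta\hat Z-\frac a3\theta^4$, and \eqref{flux} follows.
\end{proof}

\subsection{Strong convergence of $Z_n$}
\begin{prop}\label{p:strong}
We have $Z_n\to Z$ in $L_1(\Omega_T)$, and $Z$ satisfies \eqref{renorm}.
\end{prop}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $T_k(z)=\int_0^z\chi(\tau/k)\,d\tau$.

\emph{Step 1: the variance.} Since $T_k$ is nondecreasing and $1$-Lipschitz, \eqref{flux} gives
\[
\Var T_k(\hat Z)\le\Cov(\hat Z,T_k(\hat Z))\le C\frac{\mu(\theta)}\theta\av{\hat d^{\,2}}^{1/2}\big(\Var T_k(\hat Z)\big)^{1/2}
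\]
on $\{Z>0\}$. We let $k\to\infty$ and use \eqref{fatou}. This shows that $\Var\hat Z$ is finite almost everywhere and that
\begin{equation}\label{dom}
V:=\one_{\{Z>0\}}(\Var\hat Z)^{1/2}\av{\hat d^{\,2}}^{1/2}\le C\one_{\{Z>0\}}\frac{\mu(\theta)}\theta\av{\hat d^{\,2}}\in L_1(\Omega_T).
\end{equation}

\emph{Step 2: renormalization.} Let $f_k=\av{T_k(\hat Z)}$, so that $f_k\uparrow Z$. Let $b\in\CB$, with $b'=0$ outside $[0,M]$. By \eqref{bbar} and Theorem \ref{a:DL},
\[
\pt b(f_k)+\Div(b(f_k)\vu)+b^\sharp(f_k)\Div\vu=-b'(f_k)\av{T_k^\sharp(\hat Z)\hat d},
\]
with initial value $b(T_k(Z_0))$. We have $|T_k^\sharp(z)|\le z\one_{\{z>k\}}$. The right-hand side therefore vanishes on $\{Z=0\}$, and elsewhere it is bounded by
\[
C\one_{\{f_k\le M\}}\av{\hat Z^2\one_{\{\hat Z>k\}}}^{1/2}\av{\hat d^{\,2}}^{1/2}.
\]
This tends to zero almost everywhere. If $k\ge4M$ and $f_k\le M$, then $\hat Z\le2M$ with probability at least $1/2$. Comparing $\hat Z$ with an independent copy, we get $\av{\hat Z^2\one_{\{\hat Z>k\}}}\le16\Var\hat Z$. So the right-hand side is dominated by $CV$, and \eqref{renorm} follows as $k\to\infty$.

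\emph{Step 3: absence of oscillations.} Define $\Psi_k$ by
\[
\Psi_k(0)=\Psi_k'(0)=0,\qquad\Psi_k''(z)=\frac{\chi(z/k)}{z+1/k}.
\]
It is the sum of a linear function and an element of $\CB$. The function $\Psi_k^\sharp$ belongs to $\CB$, is nondecreasing and $1$-Lipschitz, and $\Psi_k^\sharp(z)\uparrow z$. We integrate the equation for $\Psi_k(Z_n)$, pass to the limit in $n$, and subtract the equation for $\Psi_k(Z)$. For almost every $t$ this gives
\[
\int_\Omega\big(\av{\Psi_k(\hat Z)}-\Psi_k(Z)\big)(t)=-\int_0^t\!\!\int_\Omega\Cov(\hat d,\Psi_k^\sharp(\hat Z))+\int_0^t\!\!\int_\Omega\big(\Psi_k^\sharp(Z)-\av{\Psi_k^\sharp(\hat Z)}\big)\Div\vu .
\]
The covariance is nonnegative by \eqref{flux}. The last integrand is bounded in absolute value by $V$, and it tends to zero almost everywhere as $k\to\infty$. The integrand on the left is nonnegative and nondecreasing in $k$. It is positive for large $k$ unless $\hat Z=Z$ almost surely. Hence $\hat Z=Z$, so $Z_n\to Z$ in measure and therefore in $L_1$.
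\end{proof}

Theorem \ref{a:DL} shows that each $T_k(Z)$ is continuous in time with values in $L_1(\Omega)$. By the $L\log L$ bound, so is $Z$. The integrability of $Z^{49/48}\theta$ is contained in \eqref{fatou}.

\subsection{Proof of Theorem \ref{t:1}}
Lemmas \ref{l:equi} and \ref{l:theta} and Proposition \ref{p:strong} identify the weak limits in $L_1(\Omega_T)$:
\begin{gather*}
R_n\vu_n\rightharpoonup R\vu,\qquad Q_n\vu_n\rightharpoonup Q\vu,\qquad\vr_n\vu_n\otimes\vu_n\rightharpoonup\vr\vu\otimes\vu,\qquad\vS_n\rightharpoonup\vS,\\
P_n\rightharpoonup p,\qquad e_n\rightharpoonup e,\qquad s_n\rightharpoonup s,\qquad s_n\vu_n\rightharpoonup s\vu .
\end{gather*}
This is true in both cases. Indeed, in Case II the viscosities are constant, the radiation terms tend to zero, and every other term containing $\theta_n$ has a density as a factor.

We can now pass to the limit in the continuity equations and in \eqref{en:n}, which gives (i) and (iv). For (ii) we use \eqref{gal} with a fixed $\vv\in X_i$, the bound \eqref{Tsmall}, and the density of $\bigcup_iX_i$.

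It remains to treat \eqref{ent:n}, where we discard the nonnegative term $q/\theta$. In Case I, $\theta_n\to\theta$ in measure, and $\kappa(\theta_n)\nabla\log\theta_n$ is bounded in $L_{8/7}(\Omega_T)$. So this flux converges weakly to $\kappa(\theta)\nabla\log\theta$. For fixed temperature, $\sigma$ is a convex function of $(\nabla\vu,\nabla\log\theta)$. By Fatou's lemma and Jensen's inequality,
\begin{equation}\label{lsc}
\liminf_n\iint\sigma_n\varphi\ge\iint\av{\hat\sigma}\varphi\ge\iint\sigma\varphi\qquad\text{for }\varphi\ge0 .
\end{equation}
This proves \eqref{entw}.\qed

\subsection{Proof of Theorem \ref{t:2}}
Only the entropy flux and the entropy production remain to be treated. By Lemma \ref{l:theta}, \eqref{lsc} holds with $\sigma\one_{\{Z>0\}}$ on the right.

We have $|G(\theta)|\le C(|\log\theta|+\theta^\beta)$ and $|\nabla G(\theta)|\le\sqrt{\kappa\sigma}$. So Lemma \ref{l:bounds} gives $\|G(\theta_n)\|_{W^1_{3/2}}\le C\omega_n$. Along a subsequence, $G(\theta_n)\,dt$ converges weakly-$*$ to a $W^1_{3/2}(\Omega)$-valued Radon measure $\CG$. Passing to the limit in \eqref{ent:n} gives the stated entropy inequality.

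Let $b\in\CB$ vanish near zero, and let $\varphi\in C^1_c([0,\infty)\times\overline\Omega)$. The embedding $W^1_{3/2}\subset L_{4/3}$ is compact. Hence $\varphi b(Z_n)\to\varphi b(Z)$ in the dual of $W^1_{3/2}(\Omega)$, uniformly in time. It follows that $\iint\varphi b(Z_n)G(\theta_n)$ converges to the integral of $\varphi b(Z)$ against $\CG$.

On the other hand, $b(Z_n)\theta_n$ is bounded in $L_\infty(0,T;L_1)$, and so
\[
\int_\Omega|b(Z_n)|\theta_n^\beta\le C\|b(Z_n)\theta_n\|_1^{1/2}\|\theta_n\|_{2\beta-1}^{\beta-1/2}\le C\omega_n^{1-1/(2\beta)} .
\]
At the times when $\omega_n\le M$, the function $G(\theta_n)$ is bounded in $L_2(\Omega)$. As in Lemma \ref{l:equi}, we conclude that $b(Z_n)G(\theta_n)$ is equi-integrable. By Lemma \ref{l:theta} its limit is $b(Z)G(\theta)$, which proves \eqref{Gid}. If $Z(t,\cdot)>0$ a.e.\ for every $t$, we let $b$ increase to $\one_{(0,\infty)}$ and obtain $\CG=G(\theta)\,dt$.\qed

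\section*{Appendix}
\setcounter{section}{1}\setcounter{thm}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}

We collect the known tools used above. The first is a form of the product lemma of Lions \cite[Lemma 5.1]{Lions}.

\begin{lem}\label{a:prod}
Let $f_n$, $g_n$ and $f_ng_n$ be equi-integrable on $\Omega_T$, with weak limits $f$, $g$ and $h$. If $f_n$ is compact in time and $g_n$ is bounded in $L_1(0,T;W^1_1(\Omega))$, then $h=fg$.
\end{lem}

\begin{proof}
Suppose first that $g_n$ is uniformly bounded, and let $\varphi\in C_c^\infty(\Omega_T)$. Since $f_n$ is equi-integrable, replacing $g_n$ by a spatial mollification changes $\iint\varphi f_ng_n$ by an amount that is small uniformly in $n$. Move the mollifier onto $\varphi f_n$. The resulting sequence converges strongly in $L_1$, and the claim follows. In general, truncate $g_n$ at height $k$, and let $k\to\infty$ using the equi-integrability of $g_n$ and $f_ng_n$.
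\end{proof}

\begin{thm}[DiPerna and Lions \cite{DL}]\label{a:DL}
Let $\vu\in L_1(0,T;\mathring W^1_1(\Omega))$, $f\in L_\infty(\Omega_T)$ and $g\in L_1(\Omega_T)$. Suppose that $\pt f+\Div(f\vu)=g$ and $f(0)=f_0$, for test functions that need not vanish on $\partial\Omega$. Then $f\in C([0,T];L_1(\Omega))$, and for every $b\in C^1$,
\[
\pt b(f)+\Div(b(f)\vu)+b^\sharp(f)\Div\vu=b'(f)g,\qquad b(f)(0)=b(f_0),
\]
in the same sense.
\end{thm}

\begin{thm}[see {\cite[Chapter 2]{Fig}}]\label{a:MA}
Let $B\subset\R^3$ be a ball and $0\le F\in L_1(B)$. There is a unique convex $\psi\in C(\overline B)$ that vanishes on $\partial B$ and has Monge--Amp\`ere measure $F\,dz$. It satisfies $\det D^2\psi=F$ almost everywhere, and $|\psi|\le C(B)\|F\|_{L_1}^{1/3}$. Weak convergence of $F$ implies locally uniform convergence of $\psi$.
\end{thm}

We also use Alexandrov's theorem in the following form: the subdifferential of a convex function is differentiable almost everywhere.

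If $w\in W^1_{r,\rm loc}(\R^2)$ with $r>2$, then
\begin{equation}\label{haj}
|w(x)-w(x')|\le C|x-x'|\big(\mathcal M|\nabla w|(x)+\mathcal M|\nabla w|(x')\big)\qquad\text{for all }x,x';
\end{equation}
see \cite{AF,CD}. A bounded real Lipschitz function on a subset of a metric space extends to the whole space with the same bound and the same Lipschitz constant (McShane). We apply this to each component of a vector field.

Finally, Trudinger's inequality \cite{Tr} states that there are $c,C>0$, depending only on $\Omega$, such that
\begin{equation}\label{trud}
\int_\Omega\exp\big(cw^2/\|w\|^2_{W^1_2}\big)\le C\qquad\text{for all }0\ne w\in W^1_2(\Omega).
\end{equation}

\end{document}
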